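\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\dist}{dist}
\newcommand{\tdist}{\overline{\dist}}

\begin{document}

\title{Near-Optimal Distance Labels for Minor-Free Graphs\\ via Partial Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{distance labeling scheme} assigns a binary string to each vertex of a graph, so that the exact distance between two vertices can be computed from their two strings alone. For unweighted undirected $n$-vertex graphs that exclude a fixed minor, separators give labels of $O(\sqrt n\log n)$ bits. The lower bound of Gavoille, Peleg, P\'erennes and Raz is $\Omega(n^{1/3})$.

We show that for every fixed $h$, $K_h$-minor-free graphs have labels of $n^{1/3}2^{O(\log^{4/5}n)}$ bits. This determines the optimal exponent for every minor-closed class: it is $0$ if the class omits a planar graph, $1$ for the class of all graphs, and $1/3$ otherwise.

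The proof carries the method that Muthukrishnan and Nikolov used for private halfspace counting over to $(\min,+)$ matrix products. We find a factorization in which the average row and column take part in few terms, keep it for the rows and columns where it is good, and recurse on the others. To apply this to minor-free graphs, we prove that distances through a vortex are minima of $n^{o(1)}$ functions that behave like planar distances.
\end{abstract}

\section{Introduction}

A \emph{distance labeling scheme} for a class $\mathcal G$ of graphs consists of an encoder and a decoder. The encoder sees a graph $G\in\mathcal G$ and gives each vertex a binary label. The decoder sees only the labels of two vertices $u$ and $v$, and must output $\dist_G(u,v)$. The \emph{length} of the scheme is the largest number of bits in a label, as a function of the number $n$ of vertices. Our input graphs are undirected and unweighted.

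Gavoille, Peleg, P\'erennes and Raz~\cite{GPPR} showed that the optimal length is $\Theta(n)$ for general graphs and $O(\log^2n)$ for graphs of bounded treewidth. For the minor-closed classes between these extremes, their bounds leave a polynomial gap. Such a class contains all planar graphs, so it needs $\Omega(n^{1/3})$ bits. It also has separators of size $O(\sqrt n)$~\cite{AST}, and storing the distances to them takes $O(\sqrt n\log n)$ bits. We show that the lower bound has the right exponent for every one of these classes.

\medskip\noindent
$\bullet$ \emph{(Labels for minor-free graphs)}
For fixed $h$, graphs without a $K_h$ minor have exact distance labels of length $n^{1/3}2^{O(\log^{4/5}n)}$ (Theorem~\ref{thm:main}).

After standard decompositions, the task is to handle the shortest paths that meet a given shortest path $S$ of length about $n^{2/3}$. In the plane, the distance functions of two vertices along one side of $S$ cross at most twice. In a minor-free graph they can cross arbitrarily often, because two paths can pass each other inside a vortex without meeting. We show that the shortest paths that follow a vortex for long enough can be hit by few vertices. As a result, each distance function is a minimum of $2^{O(\sqrt{\log n})}$ functions from families in which the planar crossing bound holds. \hfill$\blacksquare$

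\medskip\noindent
$\bullet$ \emph{(Sparse $(\min,+)$ factorizations)}
Take two families of functions $A_u$ and $B_v$ that obey the planar crossing bound, and whose slopes have total spread $M$. We write the matrix $\min_i(A_u(i)+B_v(i))$, up to an additive $1/4$, as a minimum of terms $x(u)+y(v)$. Each row and each column takes part in about $\sqrt M$ terms (Theorem~\ref{thm:fact}).

The plan comes from the algorithm of Muthukrishnan and Nikolov~\cite{MN} for private range counting, which is modeled on partial coloring in discrepancy theory. They decompose a matrix at many scales and obtain a bound only on the \emph{average} privacy loss of a point. They then serve the points whose loss is close to the average, and recurse on the rest, which inherit the hypothesis on the matrix. For us, label length plays the role of privacy loss. Their decomposition, due to Matou\v{s}ek~\cite{Mat}, is additive and does not apply to minima. We replace it by one that alternates between the two families. \hfill$\blacksquare$

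\medskip
Section~\ref{sect:prior} discusses earlier work and Section~\ref{sect:prelim} sets up the tools. The factorization is proved in Section~\ref{sect:fact} and the labels are built in Section~\ref{sect:labels}. Section~\ref{sect:ext} treats weights and additive error.

\section{Prior Work}\label{sect:prior}

Most work on the gap concerns planar graphs. Gawrychowski and Uzna\'nski~\cite{GU} reduced the planar upper bound to $O(\sqrt n)$. Abboud, Gawrychowski, Mozes and Weimann~\cite{AGMW} encoded the distances among $k$ vertices of a planar graph in $\tilde O(\sqrt{kn})$ bits, and gave labels of $\tilde O(\sqrt t)$ bits for $t\times t$ unit-Monge matrices. Rotbart and Weimann~\cite{RW} recently obtained labels of $O(n^{1/3}\log^2n)$ bits for the vertices of one face of a planar graph. These last two results are the closest predecessors of Theorems~\ref{thm:fact} and~\ref{thm:main}. With polynomially bounded edge weights, planar graphs already need $\Omega(\sqrt n\log n)$ bits~\cite{AD}.

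\vspace{3pt}\noindent\textbf{Distance patterns.}
Li and Parter~\cite{LP} used the non-crossing of shortest paths to bound the VC-dimension of the distance patterns on a face. Definition~\ref{def:planar} abstracts their argument. The tight bound on the number of patterns is in~\cite{FMW}, and Le and Wulff-Nilsen~\cite{LW} proved VC-dimension bounds for minor-free graphs.

\vspace{3pt}\noindent\textbf{Approximate labels.}
Shortest-path separators give $(1+\varepsilon)$-approximate labels for planar graphs~\cite{Thorup,Klein} and for minor-free graphs~\cite{AG}. Our outer recursion follows these papers.

\vspace{3pt}\noindent\textbf{Other tools.}
The greedy choice of hubs comes from 2-hop labeling~\cite{CHKZ}. We also use Baker's layering~\cite{Baker}, tree-cotree decompositions~\cite{Epp}, the associated tree decompositions of nearly embedded graphs~\cite{Grohe,DMW}, and the unfolding of a surface along a crossing sequence~\cite{Kutz}.

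\section{Preliminaries}\label{sect:prelim}

Logarithms are binary, and hidden constants may depend on the excluded minor. In a graph with positive edge weights, we break ties between shortest paths by an infinitesimal perturbation and speak of the \emph{chosen} paths. Subpaths of chosen paths are chosen. Hence two chosen paths that share two vertices also share the subpath between them.

Given a size bound $N$, which we may assume is large, put
\[
k=\lceil\sqrt{\log N}\,\rceil,\qquad q=2^k,\qquad\text{so that } q^k\ge N .
\]
For $0\le j\le k$, we cut an interval of at most $N$ integers into consecutive \emph{windows of level $j$}, each with $q^{k-j}$ points except possibly the last. The windows form a tree in which every node has at most $q$ children and the leaves are single points.

\subsection{Hubs}

\begin{definition}
A \emph{hub} for a matrix $\Phi:U\times V\to\mathbb R$ is a pair of functions $x:U'\to\mathbb R$ and $y:V'\to\mathbb R$, with $U'\subseteq U$ and $V'\subseteq V$, such that $x(u)+y(v)\ge\Phi(u,v)$ on $U'\times V'$. It \emph{serves} $(u,v)\in U'\times V'$ if $x(u)+y(v)\le\Phi(u,v)+1/4$. In a collection of hubs, the \emph{load} of a row or column is the number of hubs defined on it. The load of the collection is the largest of these numbers.
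\end{definition}

For a distance matrix, a vertex $z$ gives the \emph{vertex hub} $x=y=\dist(\cdot,z)$. It serves every pair that has a shortest path through $z$. A general hub need not correspond to a vertex.

\begin{lemma}\label{lm:labels}
Let $G$ be connected and unweighted. If hubs for $\dist_G$ with load $L$ serve all pairs, then $G$ has distance labels of $O(L\log n)$ bits.
\end{lemma}
\begin{proof}
Keep at most $n^2$ hubs, one for each pair. In each hub, replace $x(u)$ by $\max_{v\in V'}(\dist(u,v)-y(v))$, and then $y(v)$ by $\max_{u\in U'}(\dist(u,v)-x(u))$. The result is still a hub, and no value has increased. Shift $x$ and $y$ in opposite directions so that $\min x=0$. All values now lie in $[0,n]$, and we round them up to multiples of $1/4$. A vertex stores the names of its hubs and its values in them. The decoder outputs the floor of the least $x(u)+y(v)$ over the common hubs.
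\end{proof}

\subsection{Planar Families}

Let $\mathcal A=(A_u)_{u\in U}$ be a family of real functions on an integer interval $I$. Write $\partial A_u(i)=A_u(i)-A_u(i-1)$ whenever $i-1,i\in I$.

\begin{definition}\label{def:planar}
The family $\mathcal A$ is \emph{planar} if there are no $u,u'\in U$, $c\in\mathbb R$ and $i_1<i_2<i_3<i_4$ such that $A_u-A_{u'}$ is greater than $c$ at $i_1,i_3$ and less than $c$ at $i_2,i_4$. Its \emph{width} is $\sum_i\bigl(\max_u\partial A_u(i)-\min_u\partial A_u(i)\bigr)$.
\end{definition}

Passing to a subfamily or a subinterval preserves planarity and does not increase the width.

\begin{lemma}\label{lm:ranks}
Let $\mathcal A$ be planar and let $r=|U|$. For each $i\in I$ there is a bijection $u\mapsto\rho_u(i)$ from $U$ to $\{1/r,2/r,\dots,1\}$, such that $\partial A_u(i)<\partial A_{u'}(i)$ implies $\rho_u(i)<\rho_{u'}(i)$, and every $\rho_u$ has total variation at most $3$.
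\end{lemma}
\begin{proof}
We first show that the nonzero increments of $\psi=A_u-A_{u'}$ change sign at most twice. Otherwise, up to exchanging $u$ and $u'$, there are $p_0<\dots<p_4$ with
\[
\psi(p_0)<\psi(p_1)>\psi(p_2)<\psi(p_3)>\psi(p_4).
\]
If $\psi(p_0)<\psi(p_3)$, then $p_0,\dots,p_3$ violate planarity. If not, then $\psi(p_1)>\psi(p_4)$, and $p_1,\dots,p_4$ violate it.

At $i$, order $U$ lexicographically by $(\partial A_u(i),\partial A_u(i-1),\dots)$, and break the remaining ties by a fixed order. Let $\rho_u(i)$ be the position of $u$ divided by $r$. Each pair changes its relative order at most three times, which bounds the variation.
\end{proof}

The next lemma uses an infimal convolution to show that only the smaller of two widths matters.

\begin{lemma}\label{lm:clamp}
Let $(A_u)$ and $(B_v)$ be planar families on $I$, and let $(A_u)$ have width at most $M>0$. There is a planar family $(\tilde B_v)$ of width at most $2M$ such that, for all $u$ and $v$, the functions $A_u+\tilde B_v$ and $A_u+B_v$ have the same minimum and the same minimizers.
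\end{lemma}
\begin{proof}
Choose numbers $a^-_i<\min_u\partial A_u(i)$ and $a^+_i>\max_u\partial A_u(i)$ with $\sum_i(a^+_i-a^-_i)\le2M$. Put
\[
\kappa(j,i)=\sum_{i<p\le j}a^+_p\quad(j\ge i),\qquad
\kappa(j,i)=-\sum_{j<p\le i}a^-_p\quad(j<i),
\]
and let $\tilde B_v(i)=\min_j(B_v(j)+\kappa(j,i))$. We have $\kappa(i,i)=0$, and $A_u(i)+\kappa(j,i)>A_u(j)$ for $j\ne i$. So minima and minimizers are unchanged.

Next, $\kappa(j,i)\le\kappa(j,p)+\kappa(p,i)$, with equality when $p$ is between $j$ and $i$. Thus $\tilde B_v(i)\le\tilde B_v(p)+\kappa(p,i)$ for all $p$ and $i$. In particular $-a^+_i\le\partial\tilde B_v(i)\le-a^-_i$, which bounds the width.

To check planarity for $v,v'$ we may take $c=0$, since the construction commutes with adding constants. Call $i$ red if $\tilde B_v(i)<\tilde B_{v'}(i)$, and blue if the reverse strict inequality holds. Let $i$ be red, and let $j$ attain the minimum in $\tilde B_v(i)$. For $p$ between $j$ and $i$,
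\[
\tilde B_v(p)\le B_v(j)+\kappa(j,p)=\tilde B_v(i)-\kappa(p,i)<\tilde B_{v'}(i)-\kappa(p,i)\le\tilde B_{v'}(p).
\]
So the whole interval between $j$ and $i$ is red, and taking $p=j$ gives $B_v(j)<B_{v'}(j)$. The symmetric statement holds for blue points. Four points of alternating colors would therefore give four points, in the same order, at which $B_v-B_{v'}$ alternates in sign.
\end{proof}

\subsection{Minor-Free Graphs}

A \emph{vortex} of breadth $w$ on a sequence $z_1,\dots,z_p$ of distinct vertices is a graph $W$ with a path decomposition $X_1,\dots,X_p$ such that $z_j\in X_j$ and $|X_j|\le w$. We call $X_j$ the \emph{bag} of $z_j$.

A graph is \emph{$w$-nearly embedded} if it equals $H_0\cup W_1\cup\dots\cup W_r$ with $r\le w$, where the following hold.
\begin{itemize}
\item $H_0$ is drawn without crossings on a compact connected surface of Euler genus at most $w$ with $r$ boundary circles. It meets the boundary only in vertices.
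\item The graphs $W_a$ are pairwise disjoint. Each $W_a$ is a vortex of breadth $w$ on the vertices of the $a$-th circle, taken in order, and shares no other vertex with $H_0$.
\end{itemize}
Every subgraph of such a graph has linearly many edges, so its cliques have bounded size.

The \emph{torso} of a part of a tree decomposition is the subgraph induced by the part, with its intersection with each neighboring part made into a clique.

\begin{fact}[\cite{RS16}; see {\cite[Chapter 12]{Diestel}}]\label{fact:rs}
For every $h$ there is a $w$ such that every $K_h$-minor-free graph has a tree decomposition in which each torso becomes $w$-nearly embedded after the deletion of at most $w$ vertices.
\end{fact}

\section{Sparse Factorizations from Partial Covers}\label{sect:fact}

\begin{theorem}\label{thm:fact}
Let $(A_u)_{u\in U}$ and $(B_v)_{v\in V}$ be planar families on $I$ of width at most $M$, where $M\ge1$ and $|I|,|U|,|V|\le N$. Let $\Phi(u,v)=\min_i(A_u(i)+B_v(i))$. Then there are hubs for $\Phi$ that serve all pairs with load $\sqrt M\,2^{O(\log^{4/5}N)}$.
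\end{theorem}

The theorem follows from a partial covering statement. For $F\subseteq U\times V$, let $U(F)$ and $V(F)$ be the two projections of $F$.

\begin{lemma}\label{lm:partial}
In the setting of Theorem~\ref{thm:fact}, every nonempty $E\subseteq U\times V$ has a nonempty subset $F$ that is served by a single hub on $U(F)\times V(F)$ and satisfies
\[
\max\Bigl\{\frac{|U(F)|}{|U|},\frac{|V(F)|}{|V|}\Bigr\}\le R\,\frac{|F|}{|E|},
\qquad\text{where } R=\sqrt M\,2^{O(\log^{4/5}N)}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
Start with $E=U\times V$. Apply the lemma, remove $F$ from $E$, and repeat until $E$ is empty. The ratios $|F|/|E|$ add up to at most the harmonic sum $\sum_{a\le N^2}1/a$. So the average load on each side is at most $R'=R(1+2\ln N)$.

Let $\bar U$ and $\bar V$ be the rows and columns of load greater than $qR'$. Then $|\bar U|<|U|/q$ and $|\bar V|<|V|/q$. Remove them from all the hubs. The pairs that are no longer served lie in $\bar U\times V$ or in $U\times\bar V$. Both subproblems inherit the hypotheses, and we recurse on them with the same $N$.

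A side is empty once it has shrunk $k$ times. Hence there are at most $2^{2k}=q^2$ nonempty subproblems in all, and the total load is at most $q^3R'$.
\end{proof}

The rest of this section proves Lemma~\ref{lm:partial}. Add to every $A_u$ the same generic linear function with values in $[0,1/8]$. Now each $A_u+B_v$ has a unique minimizer $\tau(u,v)$, which we call the \emph{time} of the pair. From here on $\Phi$ denotes the perturbed matrix, and it is enough to approximate it within $1/8$.

\vspace{3pt}\noindent\textbf{Making $E$ regular.}
View $E$ as a bipartite graph. For an edge $e=(u,v)$ and a level $j$, count the edges of $E$ at $u$ whose times lie in the level-$j$ window of $\tau(e)$, and round the count up to a power of two. Do the same at $v$. The resulting list of $2k+2$ numbers takes at most
\[
Q=(\log N+2)^{2k+2}
\]
values. So there is a set $E_0\subseteq E$ of at least $|E|/Q$ edges that share one list. Denote its entries by $\alpha_0\ge\dots\ge\alpha_k$ on the side of $U$ and $\beta_0\ge\dots\ge\beta_k$ on the side of $V$.

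If $u$ has an edge of $E_0$ in a window of level $j$, then it has between $\alpha_j/2$ and $\alpha_j$ edges of $E$ there. This gives the following properties, and the same ones for $V$ and the $\beta_j$.
\begin{enumerate}
\item[(R1)] In a window of level $j$, a vertex $u$ has at most $\alpha_j$ edges of $E_0$. For $j'\ge j$, they occupy at most $2\alpha_j/\alpha_{j'}$ windows of level $j'$.
\item[(R2)] $|E_0|/|U(E_0)|\ge\alpha_0/(2Q)$ and $\alpha_0\ge|E|/(Q|U|)$.
\item[(R3)] $\alpha_j/\alpha_{j+1}\le2qQ\le Q^2$.
\end{enumerate}
For (R3), note that at most $2|E|/\alpha_j$ pairs of a vertex $u$ and a level-$j$ window carry edges of $E_0$, and each pair carries at most $q\alpha_{j+1}$ of them.

\vspace{3pt}\noindent\textbf{States.}
A \emph{state at level $\ell$} is a nonempty set $F\subseteq E_0$ whose times lie in one level-$\ell$ window $J$, together with planar families on $J$ indexed by $U(F)$ and $V(F)$. We still write these families as $(A_u)$ and $(B_v)$. We require that
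\begin{itemize}
\item $\min_J(A_u+B_v)\ge\Phi(u,v)$ on $U(F)\times V(F)$, and
\item for $(u,v)\in F$ equality holds, and $\tau(u,v)$ is the only minimizer.
\end{itemize}
The \emph{width} of the state is the larger of the two widths. Its \emph{degrees} are $|F|/|U(F)|$ and $|F|/|V(F)|$.

A state of width at most $1/8$ yields a hub. Indeed, fix $u_0\in U(F)$ and put
\begin{equation}\label{eq:hub}
x(u)=\max_J(A_u-A_{u_0}),\qquad y(v)=\min_J(A_{u_0}+B_v).
\end{equation}
Since $A_u-A_{u_0}$ varies by at most $1/8$ on $J$, the sum $x(u)+y(v)$ exceeds $\min_J(A_u+B_v)$ by an amount in $[0,1/8]$.

So we want to reduce the width while keeping the degrees large. The next lemma divides the degrees by about $f$ and $t$, and divides the width by about their product.

\begin{lemma}\label{lm:phase}
Let $\ell<\ell'$, and put $f_j=\alpha_\ell/\alpha_j$, $g_j=\beta_\ell/\beta_j$, $f=f_{\ell'}$ and $g=g_{\ell'}$. Suppose that $g_j\le Qf_j$ for $\ell\le j\le\ell'$. Let $g\le t\le Qf$ and $1\le\gamma\le Q^2$.

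Given a state at level $\ell$ with degrees at least $\alpha_\ell/\gamma$ and $\beta_\ell/\gamma$ and width at most $M'>0$, there is a state at level $\ell'$ with
\[
\text{degrees at least }\ \frac{\alpha_\ell}{30\gamma f}\ \text{ and }\ \frac{\beta_\ell}{30\gamma t},
\qquad\text{and width at most }\ \frac{Q^7M'}{ft}.
\]
The same holds with the two sides exchanged.
\end{lemma}
\begin{proof}
Let $F$ be the given state and $r=|U(F)|$, so that $r\alpha_\ell\le\gamma|F|$. Take the ranks $\rho_u$ of Lemma~\ref{lm:ranks} for its family $(A_u)$. The \emph{height} of an edge $e=(u,v)$ is $\rho(e)=\rho_u(\tau(e))$.

\emph{Most edges see slowly moving ranks.}
Let $C=6(k+1)\gamma\le Q^3$. Call $e=(u,v)\in F$ \emph{good} if, for every $\ell\le j\le\ell'$, the values of $\rho_u$ on the level-$j$ window of $\tau(e)$ lie within $C/f_j$ of each other. For given $u$ and $j$, at most $3f_j/C$ windows violate this condition. By (R1), they contain at most $3\alpha_\ell/C$ edges at $u$. Summing over $u$ and $j$ shows that at least half of $F$ is good.

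\emph{Heights at a fixed $v$ rarely rise.}
List the good edges at $v$ by increasing time, breaking ties by decreasing height. Suppose that $e=(u,v)$ precedes $e'=(u',v)$, and that their times share a window of level $j\in[\ell,\ell']$. We claim that
\begin{equation}\label{eq:rise}
\rho(e')\le\rho(e)+2C/f_j .
\end{equation}
This is clear if the times are equal. Otherwise let them be $i<i'$. Each is the unique minimizer for its edge, so
\[
A_{u'}(i')-A_{u'}(i)<B_v(i)-B_v(i')<A_u(i')-A_u(i).
\]
Thus $\partial A_{u'}(p)<\partial A_u(p)$ for some $i<p\le i'$, and so $\rho_{u'}(p)<\rho_u(p)$. Since both edges are good, \eqref{eq:rise} follows.

Split the list into groups according to the windows of level $\ell'$. By (R1) there are at most $2g$ groups. The \emph{spread} of a group is its largest height minus its smallest. By~\eqref{eq:rise}, it is at most the first height minus the last height plus $4C/f$.

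Summed over the groups, the differences between first and last heights are at most $1$ plus the total rise between consecutive groups. Classify each transition between groups by the deepest level $j<\ell'$ at which they share a window. There are at most $2g_j$ occupied windows of level $j$, and each accounts for at most $q$ transitions. So the spreads at $v$ add up to at most
\begin{equation}\label{eq:spread}
1+\sum_{j=\ell}^{\ell'-1}2qg_j\cdot\frac{2C}{f_j}+2g\cdot\frac{4C}{f}\le1+(4kq+8)CQ\le Q^4 .
\end{equation}

\emph{Boxes.}
Cut the range of heights into half-open \emph{bands} of length $\eta=Q^4/t$. Note that $\eta\ge C/f$. A \emph{box} is the set of good edges with time in a given level-$\ell'$ window and height in a given band; we ignore empty boxes. A vertex $u$ meets at most two bands in each of at most $2f$ windows, so it is in at most $4f$ boxes. By~\eqref{eq:spread}, a vertex $v$ is in at most $Q^4/\eta+4g\le5t$ boxes.

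For a box $b$, let $M_b$ be the width of $(A_u)_{u\in U(b)}$ on the window of $b$. Throughout this window, the ranks of all $u\in U(b)$ stay in the band of $b$ or in one of the two adjacent bands. At each point the increments are sorted by rank, so the difference between the increments of two consecutive ranks contributes to at most three boxes. Hence
\[
\sum_bM_b\le3M'.
\]
If $M_b>0$, then $2\le|U(b)|\le3\eta r+1$, and so $|U(b)|\le6\eta r$. For such a box, (R1) gives $|b|\le6\eta r\alpha_\ell/f\le6\eta\gamma|F|/f$.

Choose a box with probability proportional to its size. This probability is at most $2|b|/|F|$, so
\[
\mathbb E\,\frac{|U(b)|}{|b|}\le\frac{8\gamma f}{\alpha_\ell},\qquad
\mathbb E\,\frac{|V(b)|}{|b|}\le\frac{10\gamma t}{\beta_\ell},\qquad
\mathbb E\,M_b\le\frac{36\eta\gamma M'}{f}\le\frac{36Q^6M'}{ft}.
\]
For some box, each of the three quantities is at most three times its bound. Restrict both families to that box and its window, and apply Lemma~\ref{lm:clamp}.
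\end{proof}

Lemma~\ref{lm:phase} needs one side to spread over windows about as fast as the other, or faster. Which side does so may change with the level. We now show that few changes of side are needed.

\begin{proof}[Proof of Lemma~\ref{lm:partial}]
Put $\mu_j=\alpha_0/\alpha_j$ and $\nu_j=\beta_0/\beta_j$. Both sequences are nondecreasing and lie in $[1,2N]$. Let
\[
P_0=\bigl\lceil3+2\sqrt{\log_Q(2N)}\,\bigr\rceil,\qquad L=(8Q^{7P_0}M)^{1/2}.
\]
Since $P_0=O(\log^{1/4}N)$ and $\log Q=O(\sqrt{\log N}\log\log N)$, we have $L=\sqrt M\,2^{O(\log^{4/5}N)}$. We will find a state of width at most $1/8$ with degrees at least $\alpha_0/(Q^4L)$ and $\beta_0/(Q^4L)$. By~\eqref{eq:hub} and (R2), this proves the lemma with $R=Q^5L$.

Suppose first that $\mu_k,\nu_k<L$. Partition $E_0$ by time. Each class is a state of width $0$, and each vertex is in at most $2L$ classes. Choose a class with probability proportional to its size. By (R2), some class has degrees at least $\alpha_0/(8QL)$ and $\beta_0/(8QL)$.

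Otherwise, let $\ell_0\ge1$ be the first level at which $\max\{\mu_j,\nu_j\}\ge L$. By symmetry, assume $\mu_{\ell_0}\ge\nu_{\ell_0}$. By (R3), $L\le\mu_{\ell_0}\le Q^2L$. Put $\zeta_j=\lfloor\log_Q(\mu_j/\nu_j)\rfloor$. Let $\ell_1$ be the first minimizer of $\zeta$ on $[0,\ell_0]$, and let $\ell_2$ be the first maximizer of $\zeta$ on $[0,\ell_1]$. Continue alternately, and stop as soon as $\ell_P=0$.

Since $\zeta_0=0\le\zeta_{\ell_0}$, we have $\ell_1<\ell_0$. Moreover, either $\ell_1=0$ or $\zeta_{\ell_1}<0$, so $\mu_{\ell_1}\le\nu_{\ell_1}$. For $1\le a<P$, the extreme value $\zeta_{\ell_a}$ does not occur before $\ell_a$. It follows that $\ell_{a+1}<\ell_a$, and that the numbers $|\zeta_{\ell_a}-\zeta_{\ell_{a+1}}|$ are strictly decreasing positive integers. As $\mu$ and $\nu$ are monotone,
\[
\frac{P(P-1)}2\le\sum_{a=1}^{P-1}|\zeta_{\ell_a}-\zeta_{\ell_{a+1}}|\le P+2\log_Q(2N).
\]
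Hence $P\le P_0$.

On each interval $[\ell_{a+1},\ell_a]$, the sequence $\zeta$ is extreme at the left end. At a minimum, the hypothesis $g_j\le Qf_j$ of Lemma~\ref{lm:phase} holds. At a maximum, it holds with the sides exchanged. Start from the state $E_0$ with $\gamma=2Q$, and apply the lemma to these intervals from left to right. Throughout, $\gamma\le2Q\cdot30^{P_0}\le Q^2$.

On every interval but the last, take $t=g$, with the sides exchanged where needed. We reach level $\ell_1$ with degrees at least $\alpha_{\ell_1}/\gamma$ and $\beta_{\ell_1}/\gamma$, and with width at most $Q^{7(P-1)}M/(\mu_{\ell_1}\nu_{\ell_1})$.

On the last interval $[\ell_1,\ell_0]$, take $t=\mu_{\ell_0}/\nu_{\ell_1}$. It lies between $g=\nu_{\ell_0}/\nu_{\ell_1}$ and $f=\mu_{\ell_0}/\mu_{\ell_1}$. The final state has degrees at least $\alpha_0/(Q^2\mu_{\ell_0})$ and $\beta_0/(Q^2\mu_{\ell_0})$. Its width is at most $Q^{7P}M/\mu_{\ell_0}^2\le1/8$.
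\end{proof}

\section{Labels for Minor-Free Graphs}\label{sect:labels}

We first obtain planar families from a disc with a vortex. We then pass to nearly embedded graphs, and finally to their clique-sums.

\subsection{A Disc with a Vortex}

A \emph{disc with a vortex} is a positively weighted graph $\Delta\cup W$ of the following form. The graph $\Delta$ is connected and is drawn without crossings in a closed disc. Distinct vertices $z_1,\dots,z_p,s_1,\dots,s_m$ lie on the boundary in this cyclic order, and $s_1\cdots s_m$ is a path of $\Delta$, called the \emph{target}. The graph $W$ is a vortex of breadth $w=O(1)$ on $z_1,\dots,z_p$, and shares no other vertex with $\Delta$. We allow $p=0$.

\begin{lemma}\label{lm:vortex}
Suppose that $\Delta\cup W$ has at most $N$ vertices and its target has length at most $D$. For some $\lambda=2^{O(\sqrt{\log N})}$, there are at most $\lambda$ planar families on $\{1,\dots,m\}$, each with at most $N$ members and width at most $2D$, with the following property. For every vertex $u$, the function $i\mapsto\dist(u,s_i)$ is the minimum of at most $\lambda$ functions, each of which is a member of one of the families plus a constant.
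\end{lemma}
\begin{proof}
An \emph{arc} of a path is a subpath in $\Delta$ between some $z_a$ and $z_b$ with no inner vertex in $W$. The arc, and the path, \emph{jump} every index strictly between $a$ and $b$. We use the following observation.
\begin{quote}
$(*)$\quad If a path meets $X_a$ and $X_b$, where $a\le j\le b$, and does not jump $j$, then it meets $X_j$.
\end{quote}
Indeed, a vertex of $W$ outside $X_j$ has all its bags on one side of $j$. An edge of $W$ cannot join the two sides, and an arc that joins them jumps $j$.

\emph{There are few disjoint bridges.}
Let $J$ be an interval of indices. A path is a \emph{bridge} over $J$ if it meets some $X_a$ with $a\le\min J$, meets some $X_b$ with $b\ge\max J$, and does not jump every index of $J$. We claim that at most $w$ bridges over $J$ can be pairwise vertex-disjoint.

Consider all the arcs of a set of disjoint bridges. Let $b$ be the largest right end of an arc that jumps $\min J$, or let $b=\min J$ if there is no such arc. No arc jumps all of $J$, so $b\in J$. No arc jumps $b$. This is immediate if $b=\min J$. Otherwise, let $(a,b)$ be the ends of the arc defining $b$, and suppose another arc has ends $a'<b<b'$. If $a'\le a$, this contradicts the choice of $b$. If $a<a'$, we have two disjoint paths in the disc with interleaved ends, which is impossible. By $(*)$, all the bridges meet $X_b$, and the claim follows.

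\emph{Few vertices hit all double bridges.}
Fix intervals $J$ and $J'$. Consider the oriented chosen paths that can be split at a vertex into a bridge over $J$ followed by a bridge over $J'$, and fix one such splitting for each. Take a maximal set of these paths in which any two have disjoint first parts or disjoint second parts. By the claim and Ramsey's theorem, this set has at most $\binom{2w}{w}\le4^w$ members.

For any other such path $\pi$, there is a member $\pi^*$ whose first part meets the first part of $\pi$ and whose second part meets the second part of $\pi$. The two chosen paths agree between these meeting points, so $\pi$ contains the splitting vertex of $\pi^*$. Thus at most $4^w$ vertices hit all these paths.

\emph{The families.}
Use the tree of windows on $\{1,\dots,p\}$. For an inner node $J$, let $Z(J)$ be the union of the hitting sets above over all ordered pairs of children of $J$. Then $|Z(J)|\le4^wq^2$. For a leaf $J=\{j\}$, let $Z(J)=\{z_j\}$. For $x\in Z(J)$, define
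\[
\varphi_{x,J}(i)=\min_{j\in J}\bigl(\dist(x,z_j)+\dist_\Delta(z_j,s_i)\bigr).
\]
Number the elements of each $Z(J)$. For each level and each number, form a family from the corresponding functions; the windows in one family are disjoint. Add one more family, consisting of the functions $i\mapsto\dist_\Delta(u,s_i)$ for $u\in\Delta$. Every increment is bounded in absolute value by the weight of the corresponding target edge, so all widths are at most $2D$.

To see that the families are planar, regard $\varphi_{x,J}$ as the distance from a new source, drawn outside the disc and joined to each $z_j$, $j\in J$, by an edge of weight $\dist(x,z_j)$. Two sources of one family can be drawn together without crossings, with the target still on the outer face. In the last family, the sources are vertices of $\Delta$.

Let $\varphi$ and $\varphi'$ be the distance functions of two sources on $\Delta$, each computed without the other's added edges. Suppose that $\varphi-\varphi'>c$ at $s_i$. By the triangle inequality, the same holds at every vertex of $\Delta$ on a shortest path from the second source to $s_i$. Symmetrically, $\varphi-\varphi'<c$ propagates back toward the first source. A violation of Definition~\ref{def:planar} would thus give two disjoint connected subgraphs that join interleaved pairs of vertices on a face. This is impossible.

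\emph{The functions needed by $u$.}
All the functions $\dist(u,x)+\varphi_{x,J}(i)$, and $\dist_\Delta(u,s_i)$ when $u\in\Delta$, are upper bounds on $\dist(u,s_i)$. The last one is exact if the chosen path from $u$ to $s_i$ avoids $W$. Otherwise, the last vertex of that path in $W$ is some $z_j$. Call $j$ an \emph{exit} of $u$, and call the rest of the path a \emph{leg} at $j$. We may assume that $u$ has an exit.

No chosen path from $u$ jumps an exit $j$. Indeed, an arc that jumps $j$ meets a leg at $j$ in a vertex $y\notin W$. On the chosen path from $u$ to $y$, the last vertex in $W$ would then be both $z_j$ and an end of the arc.

Next we define a starting index $j_0$. If $u\in W$, choose $j_0$ with $u\in X_{j_0}$. Otherwise, call $a$ an \emph{entry} if $z_a$ is the first vertex in $W$ of some chosen path from $u$, and let $j_0$ be any entry. No exit $j$ lies strictly between two entries. If it did, a leg at $j$ would meet one of the two initial segments in a vertex outside $W$, and the chosen path to that vertex would both meet and avoid $W$. In both cases, if $j>j_0$ is an exit, then every chosen path from $u$ that meets $W$ first does so in a bag of index at most $j$. The symmetric statement holds for exits $j<j_0$.

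Mark the root window. For each marked inner node, consider its children that contain an exit. Among them, mark the one containing $j_0$, the four nearest to $j_0$ on its right, and the four nearest on its left, as far as these exist. At most $9^{k+1}$ windows are marked. We give $u$ the functions $\dist(u,x)+\varphi_{x,J}$ with $J$ marked and $x\in Z(J)$, and its function in the last family if $u\in\Delta$. Their number is $2^{O(k)}$.

Consider a chosen path from $u$ to $s_i$ with exit $j$, and let $J$ be the deepest marked window containing $j$. It suffices to show that the part $\pi$ of this path from $u$ to $z_j$ contains some $x\in Z(J)$, since then $\dist(u,s_i)=\dist(u,x)+\varphi_{x,J}(i)$. This is clear if $J$ is a leaf.

Otherwise, the child of $J$ containing $j$ is unmarked. By symmetry, suppose it lies to the right of $j_0$. Between $j_0$ and this child there are four children $J_1<J_2<J_3<J_4$, containing exits $j_1,\dots,j_4$. The path $\pi$ first meets $W$ in a bag of index at most $j_1$, ends in $X_j$, and jumps no exit. By $(*)$, it has a vertex in $X_{j_3}$. That vertex splits $\pi$ into a bridge over $J_2$ followed by a bridge over $J_4$. Hence $\pi$ meets $Z(J)$.
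\end{proof}

\subsection{Nearly Embedded Graphs}

Let $H$ be $w$-nearly embedded, with at most $n$ vertices and integer edge weights in $[1,n]$. Call the edges of weight $n$ \emph{heavy} and the others \emph{light}. We work with the metric $\tdist=\min\{\dist_H,n\}$, which does not change when heavy edges are added.

We may assume that the surface $\Sigma$ has a boundary circle. Add $O(n)$ vertices and heavy edges so that every boundary circle is a cycle of $H_0$ and every face is a triangle. Parallel edges are allowed. Any new vertices on a circle are placed after its last old vertex and get singleton bags.

The \emph{depth} of a vertex is its distance to the nearest vortex vertex. The \emph{root path} of a vertex of $H_0$ is the chosen path to its nearest vortex vertex, with ties broken by the same perturbation. It lies in $H_0$ and ends at a boundary vertex, its \emph{root}. Note that it is a chosen path of all of $H$.

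The root paths form a forest with one boundary vertex in each tree. Cutting along this forest leaves $\Sigma$ connected, so the dual graph has a spanning tree $T^*$ that crosses no forest edge. Call an edge \emph{leftover} if it is not on the boundary, not in the forest, and not crossed by $T^*$. By Euler's formula there are $1-\chi(\Sigma)=O(1)$ leftover edges. Let $\Gamma_0$ consist of these edges and the root paths of their ends.

\begin{lemma}\label{lm:geodesic}
Let $S$ be a subpath of a root path, of length at most $D$, where $D\ge1$. There are hubs for $\tdist$ with load $\sqrt D\,2^{O(\log^{4/5}n)}$ that serve every pair whose chosen path meets $S$ and has length less than $n$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the union of $\Gamma_0$ and a root path containing $S$. Cutting $\Sigma$ along $\Gamma$ gives a disc. To see this, glue the triangles along $T^*$ to get a polygon, and then close up the forest edges outside $\Gamma$, starting from the leaves.

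The \emph{corners} are the roots in $\Gamma$, the ends of leftover edges, the ends of $S$, and the vertices whose degree in $\Gamma$ is not two. Removing them splits $\Gamma$ into $O(1)$ \emph{seams}. Each seam is a subpath of a root path, and is either contained in $S$ or disjoint from it. Let $Z_0$ consist of the corners and the bags of the roots in $\Gamma$. It has $O(1)$ vertices, and their vertex hubs serve the paths that meet $Z_0$.

Cut along $\Gamma$ and delete $Z_0$. Each seam now has two copies on the boundary of the disc. Since the bags of the roots have been deleted, the vortices fall into disjoint pieces, attached along disjoint boundary intervals. If a vertex $z_j$ in one of these intervals has been deleted, put a new isolated vertex in its place and in its bag. Each piece is then a vortex of breadth $w$. Call the resulting graph the \emph{tile}.

A \emph{chain} is built from copies $T_1,\dots,T_c$ of the tile and distinct seams $\sigma_1,\dots,\sigma_c$ with $\sigma_c\subseteq S$. For $a<c$, identify one copy of $\sigma_a$ in $T_a$ with the other copy of $\sigma_a$ in $T_{a+1}$. Designate one copy of $\sigma_c$ in $T_c$ as the target. There are $O(1)$ chains.

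The discs of a chain, reflected where necessary, glue to a disc. Concatenating the vortex pieces in boundary order gives one vortex of breadth $w$. Add heavy edges to make the plane part connected. Each chain is then a disc with a vortex, on $O(n)$ vertices.

Fix a seam $\sigma=s_1\cdots s_m$ contained in $S$. For each chain with this target and each $u\notin Z_0$, fix a copy of $u$ in $T_1$. The distance in the chain from this copy to $s_i$ is at least $\tdist(u,s_i)$, because a path of length less than $n$ projects to a walk of the same length in $H$.

Conversely, suppose that the chosen path from $u$ to $s_i$ avoids $Z_0$. It meets each seam in a common subpath or not at all, and it does not leave $\sigma$ after reaching it. Follow it in $T_1$, and pass to a new tile whenever it leaves a seam on the side opposite to the current copy. This lifts the path to a chain with target $\sigma$.

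Apply Lemma~\ref{lm:vortex} to all the chains with target $\sigma$. We get $O(\lambda)$ planar families, and for each $u\notin Z_0$ a list of $O(\lambda)$ shifted members $\varphi+c$. Each listed function is at least $\tdist(u,s_i)$ at every $i$. Whenever the chosen path from $u$ to $s_i$ avoids $Z_0$, some listed function is at most $\dist(u,s_i)$ at $i$.

Apply Theorem~\ref{thm:fact} to each ordered pair of families. For each resulting hub $(x,y)$, let $x'(u)$ be the minimum of $x(\varphi)+c$ over the entries of the list of $u$ on which $x$ is defined, if there are any. Define $y'$ in the same way. By the triangle inequality for $\tdist$, the pair $(x',y')$ is a hub.

If the chosen path from $u$ to $v$ passes through $s_i$ and avoids $Z_0$, the two lists contain entries whose values at $i$ sum to at most $\dist(u,v)$. The hub that serves these two entries gives $x'(u)+y'(v)\le\dist(u,v)+1/4$. Over all seams, the load is $O(\lambda^2)$ times the load in Theorem~\ref{thm:fact}.
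\end{proof}

\begin{lemma}\label{lm:surface}
If the light edges of $H$ have total weight $O(n)$, then there are hubs for $\tdist$ with load $n^{1/3}2^{O(\log^{4/5}n)}$ that serve all pairs at distance less than $n$.
\end{lemma}
\begin{proof}
We first recall the tree decomposition of~\cite{Grohe,DMW}. To each triangle, viewed as a node of $T^*$, assign the vertices of $\Gamma_0$ and of the root paths of its three vertices. This covers every edge of $H_0$. A vertex $x\notin\Gamma_0$ is assigned to the triangles that touch its subtree in the forest. A walk around that subtree visits these triangles and crosses only edges dual to $T^*$, so they form a subtree of $T^*$. Thus we have a tree decomposition of $H_0$.

Now add to each part the bags of the roots it contains. The boundary vertices whose bags contain a given vertex form a path in $H_0$, so the result is a tree decomposition of $H$. Each part consists of $O(1)$ root paths and $O(1)$ further vertices.

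Let $D=\lceil n^{2/3}\rceil$. For an offset $o\in\{0,\dots,D-1\}$, divide the vertices into \emph{slabs} according to $\lfloor(\mathrm{depth}+o)/D\rfloor$. An edge of weight $a$ joins different slabs for at most $a$ offsets. So for some offset, only $O(n/D)$ light edges join different slabs. Take the vertex hubs of their ends. Every path of length less than $n$ that avoids these ends stays in one slab. A root path meets a slab in a subpath of length less than $D$.

For each slab, run the following recursion, starting with $Y$ equal to the slab.
\begin{enumerate}
\item Choose a part of the tree decomposition whose removal leaves at most $|Y|/2$ vertices of $Y$ in each component of $H$.
\item Apply Lemma~\ref{lm:geodesic} to the intersection of each root path of this part with the slab, and take the vertex hubs of the further vertices. Restrict all these hubs to $Y\times Y$.
\item Recurse on the nonempty intersections of $Y$ with the components.
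\end{enumerate}
A chosen path of length less than $n$ inside $Y$ either meets the part, in which case its ends are served, or lies inside one of the smaller sets. Each vertex belongs to $O(\log n)$ sets $Y$. The total load is $O(n/D)+\sqrt D\,2^{O(\log^{4/5}n)}$.
\end{proof}

\subsection{The Labeling Scheme}

\begin{theorem}\label{thm:main}
For every fixed $h$, unweighted undirected $K_h$-minor-free graphs on $n$ vertices have exact distance labels of $n^{1/3}2^{O(\log^{4/5}n)}$ bits.
\end{theorem}
\begin{proof}
Components can be named and labeled separately, so let $G$ be connected. In the decomposition of Fact~\ref{fact:rs}, choose a part $B$ such that every component of $G-B$ has at most $n/2$ vertices. The neighbors of such a component form a clique in the torso of $B$, so there are $O(1)$ of them.

Give each torso edge the length of a shortest path in $G$ between its ends with no inner vertex in $B$. If there is no such path, give it weight $n$. The weighted torso has the same distances on $B$ as $G$. A light edge is either an edge of $G$ or comes from a path through one component $C$ of $G-B$. Each $C$ accounts for $O(1)$ edges of weight at most $|C|+1$. Hence the light edges have total weight $O(n)$.

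Take the vertex hubs of the at most $w$ vertices deleted in Fact~\ref{fact:rs}, and apply Lemma~\ref{lm:surface} to the rest $H$ of the torso. Since $\min\{\dist_H,n\}\ge\dist_G$, we obtain hubs for $\dist_G$, and they serve all of $B\times B$.

The \emph{gates} of a vertex $u\notin B$ are the neighbors of its component. A vertex of $B$ is its own gate. Extend each hub by letting $x'(u)$ be the minimum of $\dist_G(u,z)+x(z)$ over the gates $z$ of $u$ at which $x$ is defined, and likewise for $y$. The loads grow by a constant factor. If a shortest path meets $B$, its first and last vertices in $B$ are gates of its ends, so its ends are now served.

Every other shortest path lies in one component of $G-B$, and we recurse on these components. Distances in a component are at least those in $G$, so its hubs are hubs for $\dist_G$. The recursion has depth $O(\log n)$, and Lemma~\ref{lm:labels} completes the proof.
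\end{proof}

\begin{cor}
Let $\mathcal G$ be a minor-closed class. The optimal length of exact distance labels for $\mathcal G$ is $O(\log^2n)$ if $\mathcal G$ omits some planar graph, $\Theta(n)$ if $\mathcal G$ contains all graphs, and $n^{1/3+o(1)}$ otherwise.
\end{cor}
\begin{proof}
In the first case $\mathcal G$ has bounded treewidth~\cite{RS5}, so the first two bounds are those of~\cite{GPPR}. In the third case $\mathcal G$ excludes some $K_h$ and contains all planar graphs. Theorem~\ref{thm:main} gives the upper bound, and the planar $\Omega(n^{1/3})$ bound of~\cite{GPPR} gives the lower bound.
\end{proof}

\section{Extensions}\label{sect:ext}

Subdividing edges preserves the absence of a $K_h$ minor for $h\ge4$. So connected minor-free graphs with positive integer edge weights of total $\Lambda$ have exact labels of length $\Lambda^{1/3+o(1)}$.

The proof also gives the trade-off for additive error. Suppose that the decoder may output any number in $[\dist(u,v),\dist(u,v)+r]$, for an integer $1\le r\le n$. In Lemma~\ref{lm:geodesic}, divide all functions by $r$ before applying Theorem~\ref{thm:fact}. For $D\ge r$, this replaces $\sqrt D$ by $\sqrt{D/r}$ in the load, and $1/4$ by $r/4$ in the error. Taking $D=\lceil n^{2/3}r^{1/3}\rceil$ in Lemma~\ref{lm:surface} gives labels of length
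\[
(n/r)^{1/3}\,2^{O(\log^{4/5}n)}.
\]
Conversely, take a planar graph on $\Theta(n/r)$ vertices and replace each edge by a path of length $r+1$. Answers with error at most $r$ determine the original distances, so $\Omega((n/r)^{1/3})$ bits are necessary.

\section{Concluding Remarks}

We have determined the exponent of exact distance labeling for every minor-closed class of unweighted undirected graphs. Handles, vortices, apices and clique-sums do not raise it above the value forced by planar graphs. Our bounds still differ by a factor $2^{O(\log^{4/5}n)}$. Most of this loss comes from alternating between the two families in Lemma~\ref{lm:partial}; the recursion in Theorem~\ref{thm:fact} and the one in Lemma~\ref{lm:vortex} each lose $2^{O(\sqrt{\log n})}$. We leave open whether the factor can be made polylogarithmic for every excluded minor.

\begin{thebibliography}{99}

\bibitem{AD} A.~Abboud and S.~Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. In \emph{FOCS}, 2016.

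\bibitem{AGMW} A.~Abboud, P.~Gawrychowski, S.~Mozes, and O.~Weimann. Near-optimal compression for the planar graph metric. In \emph{SODA}, 2018.

\bibitem{AG} I.~Abraham and C.~Gavoille. Object location using path separators. In \emph{PODC}, 2006.

\bibitem{AST} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.}, 3, 1990.

\bibitem{Baker} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM}, 41, 1994.

\bibitem{CHKZ} E.~Cohen, E.~Halperin, H.~Kaplan, and U.~Zwick. Reachability and distance queries via 2-hop labels. \emph{SIAM J. Comput.}, 32, 2003.

\bibitem{Diestel} R.~Diestel. \emph{Graph Theory}, 5th edition. Springer, 2017.

\bibitem{DMW} V.~Dujmovi\'c, P.~Morin, and D.~R. Wood. Layered separators in minor-closed graph classes with applications. \emph{J. Combin. Theory Ser. B}, 127, 2017.

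\bibitem{Epp} D.~Eppstein. Dynamic generators of topologically embedded graphs. In \emph{SODA}, 2003.

\bibitem{FMW} V.~Fredslund-Hansen, S.~Mozes, and O.~Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187, 2026.

\bibitem{GPPR} C.~Gavoille, D.~Peleg, S.~P\'erennes, and R.~Raz. Distance labeling in graphs. \emph{J. Algorithms}, 53:85--112, 2004.

\bibitem{GU} P.~Gawrychowski and P.~Uzna\'nski. A note on distance labeling in planar graphs. arXiv:1611.06529, 2016.

\bibitem{Grohe} M.~Grohe. Local tree-width, excluded minors, and approximation algorithms. \emph{Combinatorica}, 23, 2003.

\bibitem{Klein} P.~N. Klein. Preprocessing an undirected planar network to enable fast approximate distance queries. In \emph{SODA}, 2002.

\bibitem{Kutz} M.~Kutz. Computing shortest non-trivial cycles on orientable surfaces of bounded genus in almost linear time. In \emph{SoCG}, 2006.

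\bibitem{LW} H.~Le and C.~Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. In \emph{SODA}, 2024.

\bibitem{LP} J.~Li and M.~Parter. Planar diameter via metric compression. In \emph{STOC}, 2019.

\bibitem{Mat} J.~Matou\v{s}ek. Tight upper bounds for the discrepancy of half-spaces. \emph{Discrete Comput. Geom.}, 13:593--601, 1995.

\bibitem{MN} S.~Muthukrishnan and A.~Nikolov. Optimal private halfspace counting via discrepancy. In \emph{STOC}, 2012.

\bibitem{RS5} N.~Robertson and P.~D. Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B}, 41, 1986.

\bibitem{RS16} N.~Robertson and P.~D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B}, 89, 2003.

\bibitem{RW} N.~Rotbart and O.~Weimann. \~Optimal facial distance labeling in planar graphs. arXiv:2611.11479, 2026.

\bibitem{Thorup} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM}, 51, 2004.

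\end{thebibliography}
\end{document}
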